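\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,enumerate}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\fram}{\mathfrak{m}}
\newcommand{\fran}{\mathfrak{n}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\coker}{\mathrm{coker}}
\newcommand{\sep}{\mathrm{sep}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
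\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title{Gieseker's conjecture for local fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local form of Gieseker's conjecture: the punctured spectrum of an equidimensional complete local ring with algebraically closed residue field in characteristic $p$ carries no non-trivial $F$-divided bundles if it is simply connected. No condition is imposed on the singularities. The main step is a boundedness theorem for $F$-divided bundles on punctured spectra, which takes the place of the theory of semistable sheaves.
\end{abstract}

\maketitle

By a theorem of Malcev and Grothendieck \cite{Gro}, a smooth complex projective variety without non-trivial finite covers has no non-trivial flat bundles. The reason is that the topological fundamental group is finitely generated. There is no such group in characteristic $p$, but Gieseker \cite{Gie} predicted that the statement survives when flat bundles are replaced by bundles that are infinitely divisible by Frobenius, and Esnault and Mehta \cite{EM} proved this. Since \cite{SGA2}, one expects a theorem about covers and bundles on projective varieties to have a counterpart for punctured spectra of local rings; for the Lefschetz theorem, Bhatt and de Jong \cite{BdJ} found that in characteristic $p$ such a counterpart holds, up to Frobenius, for all normal singularities of dimension $\geq 4$. This paper establishes the local counterpart of Gieseker's conjecture, again with no depth or regularity hypotheses.

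\subsection*{Statement of results}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $(A,\fram)$ be a complete noetherian local $k$-algebra with residue field $k$, equidimensional of dimension $\geq 2$. Assume that $V=\Spec(A)-\{\fram\}$ is connected; for instance, $A$ could be normal. Write $F$ for the absolute Frobenius. An {\em $F$-divided bundle} on $V$ is a sequence $(E_n)_{n\geq 0}$ of vector bundles together with isomorphisms $F^*E_{n+1}\simeq E_n$. It is {\em trivial} if it is isomorphic to the constant sequence $\calO_V^{\oplus r}$. When $V$ is regular, these are the $\calO$-coherent modules over the full ring of differential operators, also called stratified bundles.

\begin{theorem}\label{thm:main}
The \'etale fundamental group $\pi_1(V)$ is trivial if and only if every $F$-divided bundle on $V$ is trivial.
\end{theorem}

What we really show is that $F$-divided bundles are approximated, in the Zariski topology, by bundles coming from finite \'etale covers (Theorem \ref{thm:density}). This gives a version of Theorem \ref{thm:main} in each rank, as well as a relative one:

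\begin{theorem}\label{thm:refined}
Let $(E_n)$ be an $F$-divided bundle of rank $r$ on $V$.
\begin{enumerate}
\item If $\pi_1(V)$ has only finitely many continuous representations in $\GL_r(\overline{\F}_p)$ up to isomorphism, then $(E_n)$ becomes trivial on a finite \'etale cover of $V$.
\item Let $A\to A'$ be a finite $k$-algebra map, where $A'$ satisfies the same hypotheses as $A$, and let $g:V'\to V$ be the map on punctured spectra. If $\pi_1(V')\to\pi_1(V)$ is trivial, then so is $g^*(E_n)$.
\end{enumerate}
\end{theorem}

Completeness cannot be weakened to henselianity (Example \ref{ex:hens}). The earlier results in this direction are global. The theorem of \cite{EM} was extended to normal proper varieties by Langer and Zhang \cite{LZ}, and to the smooth loci of normal projective varieties over $\overline{\F}_p$ by Esnault and Srinivas \cite{ES16}. Relative versions are studied in \cite{ES19,Lan}, and a tame version in \cite{Kin}. The local theorem does not reduce to these by resolving singularities: covers of $V$ can be wildly ramified along the exceptional divisor, and are then invisible on it (Example \ref{ex:artin}). We stress that our bundles are locally free on all of $V$. For isolated singularities, and in particular for normal surfaces, $V$ is the regular locus of $\Spec(A)$; for non-isolated ones, we do not prove the analogous statement for the regular locus.

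\subsection*{An outline of the proof}
From \cite{EM} we take the overall plan: place the $E_n$ in a parameter space of finite type, and use Hrushovski's theorem \cite{Hru} to find points that are periodic under Frobenius; such points come from \'etale covers. In the projective case, this plan is carried out using semistability, moduli spaces of sheaves, and the specialisation map for $\pi_1$. We have none of these for $V$.

Our substitute for the first is a bound on denominators: a single power of $\fram$ is generated by determinants of pairings between sections of $E_n$ and of $E_n^\vee$, for all $n$. On the regular locus this comes from an argument familiar in the theory of test elements \cite{HH}. We spread it over the singular locus by induction on the dimension, lifting sections from thickened hypersurfaces as in \cite{BdJ}. The bound implies that each $E_n$ is determined by a jet of fixed order, so strong approximation yields a constructible set $\calN$ of isomorphism classes on which Frobenius acts. Finally, instead of specialising $V$ to $\overline{\F}_p$, we specialise only the dynamical system. After the inseparable structure of $\calN$ is fixed using fields of moduli, Frobenius acts with vanishing differential, and so its periodic points lift back to $k$.

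\section{Bounded families of bundles}\label{sec:bounded}

Here we construct the parameter space. In \S\ref{ss:det} we define boundedness, and in \S\ref{ss:bdd} we prove it for $F$-divided bundles. Bounded families are shown to be finitely determined in \S\ref{ss:findet}, and are parametrised in \S\ref{ss:param}.

\subsection{The determinant ideal}\label{ss:det}

\begin{notation}\label{not}
Let $(A,\fram)$ be a {\em reduced} complete noetherian local $k$-algebra with residue field $k$, equidimensional of dimension $d\geq 2$. Its punctured spectrum $V$ may be disconnected for now. The ring $H^0(V,\calO_V)$ lies between $A$ and its normalisation, so $H^0(V,\calO_V)/A$ has finite length. For a field $L\supset k$, let $A_L=\lim (A/\fram^n\otimes_k L)$, with punctured spectrum $V_L$. This is a complete noetherian local ring, and $A_L\to A_{L'}$ is faithfully flat for $L\subset L'$. All bundles have constant rank $r\geq 1$. A map is said to {\em factor through a free module} if it factors through one of finite rank.
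\end{notation}

\begin{definition}
For a bundle $E$ on a scheme $Y$, let $I(E)\subset H^0(Y,\calO_Y)$ be the ideal of finite sums of determinants $\det(f_i(e_j))$, where $e_1,\dots,e_r\in H^0(Y,E)$ and $f_1,\dots,f_r\in H^0(Y,E^\vee)$. A set of bundles on $V$ is {\em bounded} if there is a $c$ with $\fram^c\subset I(E)$ for every $E$ in the set.
\end{definition}

Since $V$ is quasi-affine, any single bundle is bounded. The ideal $I(E)$ measures how far $E$ is from being free:

\begin{lemma}\label{lem:stable}
If $y\in I(E)$, then $y\cdot\id_E$ factors through a free module. If $y\cdot \id_E$ factors through a free module, then $y^r\in I(E)$.
\end{lemma}
\begin{proof}
Given $e:\calO^{\oplus r}\to E$ and $f:E\to\calO^{\oplus r}$, a local computation gives $\det(fe)\cdot\id_E=e\circ\mathrm{adj}(fe)\circ f$. The second claim is the Cauchy--Binet formula.
\end{proof}

Bounded sets can be written down with matrices of a fixed size. For $s,c\geq 1$, let $W_{s,c}(L)$ be the set of $s\times s$ matrices $w$ over $A_L$ whose $(r+1)$-minors vanish, and whose $r$-minors generate an ideal containing $\fram^c$. For such a $w$, the image of $w$ on $V_L$ is a subbundle $E_w\subset\calO^{\oplus s}$ of rank $r$.

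\begin{lemma}\label{lem:matrix}
For a bounded set of bundles on $V$, there are $s,c$ such that each member is isomorphic to $E_w$ for some $w\in W_{s,c}(k)$.
\end{lemma}
\begin{proof}
Choose $b$ with $\fram^bH^0(V,\calO_V)\subset A$, and use only sections $e_j\in\fram^bH^0(V,E)$. All pairings then lie in $A$, and the determinants span an ideal of $A$ containing $\fram^c$, with $c$ independent of $E$. At most $\dim_k A/\fram^{c+1}$ determinants are needed to span this ideal modulo $\fram^{c+1}$, and by Nakayama the ideal they generate contains $\fram^c$. The sections occurring in them give maps $\calO^{\oplus s}\to E\to\calO^{\oplus s}$ with $s=r\dim_kA/\fram^{c+1}$. The first is surjective and the second is locally split injective, so we take $w$ to be the composite.
\end{proof}

\subsection{$F$-divided bundles are bounded}\label{ss:bdd}

We keep Notation \ref{not}, fix an $F$-divided bundle $(E_n)$ on $V$, and prove:

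\begin{theorem}\label{thm:bounded}
The set $\{E_n\}$ is bounded.
\end{theorem}

We begin on the regular locus, with a variant of the standard construction of test elements \cite{HH}.

\begin{lemma}\label{lem:test}
If $A[1/x]$ is regular, then there is a $b$ such that, for all $q=p^n$, multiplication by $x^b$ on $A^{1/q}$ factors through a free $A$-module, and there is an $A$-linear map $A^{1/q}\to A$ sending $1$ to $x^b$.
\end{lemma}
\begin{proof}
After inverting $x$, the finite $A$-module $A^{1/p}$ is projective and $A\to A^{1/p}$ splits. So both claims hold for $q=p$ with some exponent $a$. We show by induction that $b=2a$ works for all $q$. Take $p$-th roots in the statement for $q$, and note that $2a/p\leq a$. We find that $x^a$ on $A^{1/pq}$ factors through a free $A^{1/p}$-module, and that some $A^{1/p}$-linear map $A^{1/pq}\to A^{1/p}$ sends $1$ to $x^a$. Combining this with the case $q=p$ gives the statement for $pq$.
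\end{proof}

\begin{lemma}\label{lem:generic}
If $x\in\fram$ and $A[1/x]$ is regular, then a fixed power of $x$ lies in $I(E_n)$ for all $n$. In particular, Theorem \ref{thm:bounded} holds if $V$ is regular.
\end{lemma}
\begin{proof}
Choose $c$ with $x^c\in I(E_0)$, and $b$ as in Lemma \ref{lem:test}. The projection formula gives $F^n_*E_0\simeq E_n\otimes F^n_*\calO_V$, so $x^b\cdot\id_{E_n}$ factors through $F^n_*E_0$. Multiplication by $x^c$ on $F_*^nE_0$ is $F^n_*(x^{cp^n})$, so it factors through a finite sum of copies of $F^n_*\calO_V$ by Lemma \ref{lem:stable}. On the latter, $x^b$ factors through a free module. Hence $x^{r(2b+c)}\in I(E_n)$ by Lemma \ref{lem:stable}.
\end{proof}

The induction will pass through non-normal rings even when $A$ is normal, so it has to start with the following case.

\begin{lemma}\label{lem:dim2}
Theorem \ref{thm:bounded} holds if $d=2$.
\end{lemma}
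\begin{proof}
Let $B$ be the normalisation of $A$, and let $\widetilde V\subset\Spec(B)$ be the preimage of $V$; it is regular. Choose a non-zero divisor $x\in\fram$ with $xB\subset A$, and $t\in\fram$ with $(x,t)$ primary to $\fram$. Lemma \ref{lem:generic}, applied to $A$ and to the local factors of $B$, gives $b,c$ with
\[ x^b\in I(E_n)\quad\text{and}\quad t^c\in I(E_n|_{\widetilde V})\quad\text{for all }n. \]
It is enough to find a fixed power of $t$ in every $I(E_n)$.

The locus $x=0$ in $V$ consists of finitely many points. Fix one, with residue field $K$, and let $K_i$ be the residue fields at the points of $\widetilde V$ above it. These are complete discretely valued fields; we normalise the valuations so that $t$ has value $1$. The {\em distance} between two lattices in a vector space over such a field is the largest absolute value of the valuation of an elementary divisor. We call two sequences of lattices, indexed by $n$, {\em close} if their distance is bounded independently of $n$.

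Let $\Lambda_{n,i}\subset E_n\otimes K_i$ and $\Lambda'_{n,i}\subset E_n^\vee\otimes K_i$ be the $\calO_{K_i}$-lattices spanned by sections over $\widetilde V$. They pair into $\calO_{K_i}$, with discriminant dividing $t^c$. Writing $(-)^*$ for dual lattices, we get
\begin{equation}\label{eq:lattice}
F^*\Lambda_{n+1,i}\subset\Lambda_{n,i}\subset(\Lambda'_{n,i})^*\subset(F^*\Lambda'_{n+1,i})^*\subset t^{-pc}F^*\Lambda_{n+1,i}.
\end{equation}
We claim that there are $\calO_K$-lattices $\Lambda_n\subset E_n\otimes K$ whose extensions to each $K_i$ are close to $\Lambda_{n,i}$.

Let $K'/K$ be a finite normal extension into which all the $K_i$ embed, and set $G=\Aut(K'/K)$. Extending the $\Lambda_{n,i}$ along all $K$-embeddings $K_i\to K'$ gives a finite $G$-stable set of lattices in $E_n\otimes K'$. Let $\delta_n$ be its diameter. Frobenius pullback multiplies distances by $p$, so \eqref{eq:lattice} gives $p\delta_{n+1}\leq\delta_n+2pc$. Thus $\delta_n$ is bounded, and the sum $\Sigma_n$ of these lattices is $G$-stable and close to each of them. Let $K^s$ be the separable closure of $K$ in $K'$, and choose $a$ with $(K')^{p^a}\subset K^s$. The lattice $F^{a*}\Sigma_{n+a}$ is close to $\Sigma_n$ by \eqref{eq:lattice}, and has a basis in $E_n\otimes K^s$. It is therefore extended from a $G$-stable $\calO_{K^s}$-lattice $\Sigma_n^s$. Let $\beta_j\in\calO_{K^s}$ be a $K$-basis of $K^s$, with dual basis $\beta_j^*$ for the trace form. The identity $v=\sum_j\beta_j^*\sum_{\sigma\in G}\sigma(\beta_jv)$ shows that $\Lambda_n=(\Sigma_n^s)^G$ spans a lattice close to $\Sigma^s_n$. This proves the claim.

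Now let $\fran=\sqrt{xB}$. The normalisation of $B/\fran$ is the product of all the $\calO_{K_i}$, taken over all the points, and its conductor contains a power of $t$. Choose bases of the lattices $\Lambda_n$, together with the dual bases. By the claim, there is an $m$ independent of $n$ such that $t^m$ times these vectors lift, simultaneously at all the points, to sections $e_1,\dots,e_r$ of $E_n$ and $f_1,\dots,f_r$ of $E_n^\vee$ over $\widetilde V$. Their determinant $\delta\in B$ satisfies $\delta\equiv t^{2mr}$ modulo $\fran$. Fix $q=p^j$ with $\fran^{[q]}\subset x^{b+1}B\subset x^bA$. In local bases on $V$, the coordinates of the $e_i$ and $f_i$ lie in $\calO_V+\fran\calO_V$, so their $q$-th powers lie in $\calO_V$. Hence, for $n\geq j$, the pullbacks of the $e_i$ and $f_i$ under $F^j$ are sections of $E_{n-j}$ and $E_{n-j}^\vee$ over $V$. So $\delta^q\in I(E_{n-j})$. As $\delta^q-t^{2mrq}\in x^bA$, we conclude that $t^{2mrq}\in I(E_{n-j})$.
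\end{proof}

In higher dimensions we lift sections from a thickened hypersurface. As in \cite[\S 1.1]{BdJ}, this rests on an annihilator for $H^1$; the point here is that the annihilator does not depend on $n$.

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
We use induction on $d$, and may assume $d\geq 3$. Choose a non-zero divisor $x\in\fram$ with $A[1/x]$ regular. By local duality, a power of $x$ kills $H^1(V,\calO_V)=H^2_\fram(A)$, since $A$ is equidimensional of dimension $>2$ and $A[1/x]$ is Cohen--Macaulay. Lemmas \ref{lem:stable} and \ref{lem:generic} then give a $b\geq 1$ such that, for all $n$,
\[ x^b\in I(E_n),\qquad x^b\cdot H^1(V,E_n)=0,\qquad x^b\cdot H^1(V,E_n^\vee)=0. \]
Let $Y\subset V$ be defined by $x^{2b}$. By induction, the bundles $E_n|_{Y_{\mathrm{red}}}$ are bounded. Some power $F^j$ of the Frobenius of $Y$ factors through $Y_{\mathrm{red}}$, so $E_n|_Y$ is a pullback of $E_{n+j}|_{Y_{\mathrm{red}}}$. Hence $\fram^c\subset I(E_n|_Y)$ for a $c$ independent of $n$.

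Given a section of $E_n$ modulo $x^{2b}$, the obstruction to lifting its reduction modulo $x^b$ to $V$ is $x^b$ times the obstruction to lifting the section itself. It therefore vanishes, and the same holds for $E_n^\vee$. So each $y\in\fram^c$ is congruent modulo $x^b\calO_V$ to an element of $I(E_n)$. Since $x^b\in I(E_n)$, we get $\fram^c\subset I(E_n)$.
\end{proof}

\subsection{Finite determinacy}\label{ss:findet}

A bundle in a bounded set is determined by a jet of its matrix. Statements of this type go back to Maranda and Elkik, and our induction is modelled on \cite{Elk}; we give the proof because we need uniformity.

\begin{proposition}\label{prop:det}
Given $s$ and $c$, there is an $N$ such that for every field $L\supset k$ and all $w,w'\in W_{s,c}(L)$ with $w\equiv w'$ modulo $\fram^N$, we have $E_w\simeq E_{w'}$.
\end{proposition}
\begin{proof}
Let $\delta$ be an $r$-minor of $w$. The adjugate of the corresponding block, extended by zeros, is a matrix $v$ with $wvw=\delta w$, because the $(r+1)$-minors vanish. So $\delta-wv$ defines a factorisation of $\delta$ on $Q=\coker(w)$ through a free module. Thus every element of $\fram^c$ acts on $Q$, and likewise on $Q'=\coker(w')$, by a map that factors through a free module.

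We claim that for each ideal $J\subset\fram$ there is an $N$, independent of $L$, $w$ and $w'$, such that every map $Q\to Q'/(J+\fram^N)Q'$ agrees modulo $\fram$ with a map $Q\to Q'/JQ'$. This is clear if $A/J$ is artinian. Otherwise choose $x\in\fram^c$ with $\dim A/(J,x)<\dim A/J$, and $a\geq 1$ such that $x^{a-1}$ kills the $x$-power torsion of $A/J$, and hence of $A_L/JA_L$. As $x$ on $Q'$ factors through a free module, $x^a$ kills the $x$-power torsion of $M=Q'/JQ'$. So $x:x^aM\to x^{a+1}M$ is bijective, and the inclusion $x^{a+1}M\to x^aM$ is $x$ times an isomorphism. It induces zero on $\Ext^1(Q,-)$, as this functor is killed by $x$. Consequently, for any map $Q\to M/x^{a+1}M$, the induced map $Q\to M/x^aM$ lifts to $M$. The claim for $J$ thus follows from the claim for $(J,x^{a+1})$, which holds by induction on the dimension.

Take $J=0$. If $w\equiv w'$ modulo $\fram^N$, the claim gives surjections $Q\to Q'$ and $Q'\to Q$, so $Q\simeq Q'$. Over a local ring, two surjections from the same finite free module onto a given module differ by an automorphism. Hence $\im(w)\simeq\im(w')$.
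\end{proof}

\subsection{A parameter space}\label{ss:param}

We use the strong approximation theorem \cite{PP}: for a finite system of polynomial equations over a complete noetherian local ring and any $N$, there is a $j$ such that each solution modulo $\fram^j$ is congruent modulo $\fram^N$ to a true solution. We view $(A/\fram^N)^{\oplus\nu}$ as an affine space over $k$.

\begin{lemma}\label{lem:approx}
Fix a finite system of polynomial equations over $A$ in $\nu$ unknowns, and an integer $N$.
\begin{enumerate}
\item There is a constructible subset of $(A/\fram^N)^{\oplus\nu}$ whose $\Omega$-points, for each algebraically closed $\Omega\supset k$, are the reductions of the solutions in $A_\Omega$.
\item If $\Omega$ has finite transcendence degree over $k$, then each solution in $A_\Omega$ is congruent modulo $\fram^N$ to a solution in $A_L$, where $L\subset\Omega$ is the separable closure of a finitely generated extension of $k$.
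\end{enumerate}
\end{lemma}
\begin{proof}
For $j\geq N$, the solutions modulo $\fram^j$ form a $k$-scheme of finite type. Its image $C_j$ modulo $\fram^N$ is constructible. Strong approximation over $A$ shows that the sets $C_j(k)$, and hence the $C_j$, stabilise. Strong approximation over $A_\Omega$ identifies the $\Omega$-points of the stable value, proving (1).

For (2), choose a transcendence basis $t_1,\dots,t_m$, so that $\Omega$ is the increasing union of the fields $L_e=k(t_1^{1/p^e},\dots,t_m^{1/p^e})^{\sep}$. These fields are all isomorphic over $k$. So the $A$-algebras $A_{L_e}$ are isomorphic, and one $j$ works in the strong approximation theorem for all of them. Modulo $\fram^j$, the given solution is defined over some $L_e$.
\end{proof}

\begin{assumption}\label{ass}
From now on, $A=H^0(V,\calO_V)$. If $V$ is connected, then $H^0(V,\calO_V)$ is local, and replacing $A$ by this ring achieves the assumption without changing $V$. By flat base change, $A_L=H^0(V_L,\calO)$ for all $L$.
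\end{assumption}

A map between constructible sets is {\em definable} if its graph is constructible. Its value at a point then lies in the perfect closure of the field generated by that point. Every constructible equivalence relation is given by the fibres of a definable map to an affine space (elimination of imaginaries, see \cite[\S 3.2]{Mar}).

\begin{proposition}\label{prop:param}
Fix $s$ and $c$. There is a constructible subset $\calN$ of an affine space over $k$ whose $\Omega$-points, functorially in the algebraically closed field $\Omega\supset k$, are the isomorphism classes of the bundles $E_w$ with $w\in W_{s,c}(\Omega)$. Moreover:
\begin{enumerate}
\item $[E]\mapsto[F^*E]$ is a definable map $\phi$ to $\calN$, defined on the constructible subset where $[F^*E]$ belongs to $\calN$.
\item Let $A\to A'$ be a finite $k$-algebra map, with $A'$ as in Notation \ref{not} and Assumption \ref{ass}. Then the classes in $\calN(k)$ that become trivial on $V'$ form a constructible set.
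\end{enumerate}
\end{proposition}
\begin{proof}
Membership in $W_{s,c}$ is a system of polynomial equations in $w$ and some auxiliary unknowns. For $w\in W_{s,c}(\Omega)$ and $w'\in W_{s,c'}(\Omega)$, we claim that $E_w\simeq E_{w'}$ if and only if there is a $z\in W_{s,c+c'}(\Omega)$ such that the $(r+1)$-minors of the block matrices $\binom{w}{z}$ and $(w'\ z)$ vanish. Indeed, such a $z$ has the same kernel as $w$ and the same image as $w'$ on $V_\Omega$. Conversely, an isomorphism gives a matrix
\[ z:\calO^{\oplus s}\to E_w\simeq E_{w'}\to\calO^{\oplus s} \]
over $A_\Omega$, and its inverse gives a matrix $z'$. As $\wedge^rE_w$ is a line bundle, any product of an $r$-minor of $w$ with one of $w'$ equals a product of an $r$-minor of $z$ with one of $z'$. So $z\in W_{s,c+c'}(\Omega)$, which proves the claim.

Choose $N$ as in Proposition \ref{prop:det}. By Lemma \ref{lem:approx} (1) and the claim, the reductions modulo $\fram^N$ of the elements of $W_{s,c}$ form a constructible set, and isomorphism of bundles is a constructible equivalence relation on it. Let $\calN$ be the quotient.

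We have $F^*E_w=E_{w^{(p)}}$, where $w^{(p)}$ is obtained by raising the entries of $w$ to the $p$-th power. This matrix lies in $W_{s,c'}$ for a fixed $c'$. So the relation $F^*E_w\simeq E_{w'}$ is also expressed by polynomial equations, and (1) follows. Similarly, the image of $w$ over $A'$ lies in $W_{s,c'}$ for a fixed $c'$. By the preceding discussion for $A'$, triviality of the resulting bundle is a constructible condition on a jet of fixed order of this image, and hence on a jet of $w$. This gives (2).
\end{proof}

\section{Frobenius periodic bundles}\label{sec:periodic}

Call a bundle $E$ {\em periodic} if $F^{m*}E\simeq E$ for some $m\geq 1$. On a connected scheme of characteristic $p$, such a bundle is associated to a continuous representation of $\pi_1$ in $\GL_r(\F_{p^m})$; see \cite[Proposition 4.1.1]{Katz} or \cite{LS}. So our task is to find periodic points of $\phi$. We give a criterion for their existence in \S\ref{ss:points}, prepare for its use in \S\ref{ss:fields}, and prove the theorems in \S\ref{ss:proofs}. Some examples are collected in \S\ref{ss:ex}.

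\subsection{Periodic points of inseparable correspondences}\label{ss:points}

We recall a theorem of Hrushovski \cite{Hru}; a geometric proof is given in \cite[Theorem 0.1]{Var}.

\begin{theorem}\label{thm:hru}
Let $a,b:\Gamma\to S$ be dominant maps of geometrically irreducible varieties over $\F_q$, and let $\sigma$ be the $q$-power Frobenius. For $j\gg 0$, there is a $\gamma\in\Gamma(\overline{\F}_q)$ with $b(\gamma)=\sigma^j(a(\gamma))$.
\end{theorem}

This produces periodic points over $\overline{\F}_p$, as in \cite{Fak,EM}. Over larger fields there need not be any: consider multiplication by a transcendental element on $\mathbf{G}_m$. The following condition on differentials rules out such behaviour.

\begin{lemma}\label{lem:cycle}
Let $a,b:\Gamma\to S$ be dominant maps of smooth irreducible $k$-varieties, with $a$ \'etale and $db=0$. Then there are $n\geq 1$ and points $\gamma_i\in\Gamma(k)$, indexed by $i\in\Z/n$, with $b(\gamma_i)=a(\gamma_{i+1})$ for all $i$.
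\end{lemma}
\begin{proof}
Spread everything out over a finitely generated subring $R\subset k$, so that the hypotheses hold on all geometric fibres. On a closed fibre, take $\gamma$ and $j$ as in Theorem \ref{thm:hru}. The sequence $\gamma_i=\sigma^{ij}(\gamma)$ satisfies the required equations, and has some finite period $n$. Let $P\subset\Gamma^n$ be the $R$-scheme defined by these equations. It is the equaliser of two maps $\Gamma^n\to S^n$, one \'etale and one with zero differential, so $P$ is \'etale over $R$. Being non-empty, $P$ has a point over the generic point of $\Spec(R)$, and hence a $k$-point.
\end{proof}

\subsection{Fields of definition}\label{ss:fields}

The set $\calN$ is only canonical up to inseparable changes of coordinates, so the differential of $\phi$ has no meaning yet. To give it one, we show that a bundle has a smallest separably closed field of definition.

\begin{proposition}\label{prop:field}
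Let $\eta\in\calN(\Omega)$ be the class of a bundle $E$ on $V_\Omega$, where $\Omega$ is an algebraic closure of $k(\eta)$. There is a finitely generated extension $\kappa\subset\Omega$ of $k$ such that:
\begin{enumerate}
\item $k(\eta)$ is contained in the perfect closure of $\kappa$.
\item For a separably closed field $k\subset L\subset\Omega$, the bundle $E$ descends to $V_L$ if and only if $\kappa\subset L$.
\end{enumerate}
\end{proposition}
\begin{proof}
The $A_\Omega$-module $M=H^0(V_\Omega,E)$ is finite, as $E\subset\calO^{\oplus s}$. By flat base change, $E$ descends to $L$ if and only if $M$ does. We shall use that a finite $A_\Omega$-module is determined by its truncations. Indeed, if $M/\fram^jM\simeq M'/\fram^jM'$ for all $j$, then the Mittag-Leffler property of the system $\Hom(M,M'/\fram^jM')$ gives a surjection $M\to M'$, and by symmetry there is one in the other direction.

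The $A/\fram^j$-modules of a given length form an algebraic stack of finite type over $k$. The truncation $M/\fram^jM$ defines a point of this stack; let $\kappa_j\subset\Omega$ be the field over which its residual gerbe lives \cite[\S 11]{LMB}. A gerbe is smooth over its base, so it has points over separably closed fields. Hence $M/\fram^jM$ descends to a separably closed $L$ exactly when $\kappa_j\subset L$. Also, its isomorphism class is fixed by $\Aut(\Omega/\kappa_j)$. Let $\kappa_\infty$ be the compositum of the $\kappa_j$.

The group $\Aut(\Omega/\kappa_\infty)$ fixes the class of $M$, and hence fixes $\eta$. So $\kappa_\infty$ satisfies (1). It also satisfies (2). One direction is clear. For the other, suppose $\kappa_\infty\subset L$, and choose descents $M_j$ of the truncations. By the Noether--Deuring theorem, $M_{j+1}/\fram^jM_{j+1}\simeq M_j$ over $L$. Then $\lim M_j$ is a finite $A_L$-module whose base change has the same truncations as $M$.

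It remains to replace $\kappa_\infty$ with a finitely generated subfield. Choose a finitely generated $\kappa\subset\kappa_\infty$ satisfying (1), so that $\Omega$ is algebraic over $\kappa$. By Lemma \ref{lem:approx} (2) and Proposition \ref{prop:det}, $E$ descends to the separable closure $L_0$ of a finitely generated extension of $k$. Thus $\kappa^{\sep}\subset\kappa_\infty^{\sep}\subset L_0$, and $L_0$ is finite over $\kappa^{\sep}$. After adjoining finitely many elements of $\kappa_\infty$ to $\kappa$, we have $\kappa^{\sep}=\kappa_\infty^{\sep}$, and then $\kappa$ satisfies (2).
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

Fix an $F$-divided bundle $(E_n)$ on $V$. By Theorem \ref{thm:bounded} and Lemma \ref{lem:matrix}, we can choose $s$ and $c$ so that every $E_n$ defines a point $x_n\in\calN(k)$. These points satisfy $\phi(x_{n+1})=x_n$.

\begin{theorem}\label{thm:density}
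Assume that the set $\{x_n\}$ is infinite. Then its Zariski closure has a positive dimensional irreducible component $Z$ in which the classes of periodic bundles are dense.
\end{theorem}
\begin{proof}
Let $X$ be the closure of $\{x_n\}$ in the ambient affine space, and let $Z_1,\dots,Z_h$ be its components of maximal dimension. The constructible set $\phi(X)$ contains all the $x_n$, so it contains the generic point of each $Z_i$. Definable maps do not raise transcendence degree, so each of these generic points is the image of another one. As there are only finitely many, some $\phi^m$ with $m\geq 1$ sends the generic point of some $Z=Z_i$ to itself.

Let $\Omega$ be an algebraic closure of $k(Z)$, let $\eta\in\calN(\Omega)$ be the tautological point, and let $E$ be the corresponding bundle on $V_\Omega$. Both $\eta$ and $\phi^m(\eta)$ are generic in $Z$, so $\phi^m(\eta)=\tau(\eta)$ for some $\tau\in\Aut(\Omega/k)$. In other words, $F^{m*}E$ is isomorphic to the conjugate of $E$ by $\tau$. Take $\kappa$ as in Proposition \ref{prop:field}, and set $L=\kappa^{\sep}$, so that $E$ descends to $L$. The Frobenius of $A_L$ has image in $A_{L^p}$, so $F^{m*}E$ descends to the separably closed field $L^p$. Hence $E$ descends to $\tau^{-1}(L^p)$, and Proposition \ref{prop:field} (2) gives
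\[ \tau(\kappa)\subset L^p. \]

Choose a finite separable extension $\kappa'/\kappa$ with $\tau(\kappa)\subset(\kappa')^p$. For suitable smooth models $S$ of $\kappa$ and $\Gamma$ of $\kappa'$, the inclusion $\kappa\subset\kappa'$ defines an \'etale map $a:\Gamma\to S$, and $\tau$ defines a dominant map $b:\Gamma\to S$ with $db=0$. By Proposition \ref{prop:field} (1), after shrinking $S$, the point $\eta$ extends to a definable map $\theta:S\to Z\cap\calN$. The identity
\[ \theta\circ b=\phi^m\circ\theta\circ a \]
holds at the generic point of $\Gamma$, and so everywhere after shrinking $\Gamma$. Given a non-empty open $U\subset Z$, we may shrink $\Gamma$ further so that $\theta\circ a$ lands in $U$. For points $\gamma_i$ as in Lemma \ref{lem:cycle}, the point $\theta(a(\gamma_0))\in U(k)$ is fixed by $\phi^{mn}$.
\end{proof}

Completeness lets us pass from the bundles $E_n$ back to the $F$-divided bundle:

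\begin{lemma}\label{lem:trivial}
If $E_n$ is trivial for infinitely many $n$, then $(E_n)$ is trivial.
\end{lemma}
\begin{proof}
All the $E_n$ are then trivial, so the modules $M_n=H^0(V,E_n)$ are free over $A$. The Frobenius-linear maps $F:M_{n+1}\to M_n$ carry bases to bases. As $k$ is perfect, they are bijective modulo $\fram$. Choose bases $e_n$ of the $M_n$ that are compatible modulo $\fram$. Then $F^{j+1}(e_{n+j+1})\equiv F^j(e_{n+j})$ modulo $\fram^{p^j}$, so the limits $\lim_jF^j(e_{n+j})$ exist. They form compatible bases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:refined}]
A power of Frobenius factors through $V_{\mathrm{red}}$, so nilpotents affect neither $F$-divided bundles nor \'etale covers. We may therefore assume that $A$ and $A'$ are reduced and satisfy Assumption \ref{ass}.

Suppose first that $\{x_n\}$ is finite. Then infinitely many $E_n$ are isomorphic to one bundle $E$, which is necessarily periodic. So $E$ is trivial on a connected finite \'etale cover $T\to V$. This cover is the punctured spectrum of the finite local $A$-algebra $H^0(T,\calO_T)$, so $(E_n)$ is trivial on $T$ by Lemma \ref{lem:trivial}. This proves (1) in this case. It also proves (2), as $g$ factors through $T$.

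Now suppose that $\{x_n\}$ is infinite, and take $Z$ as in Theorem \ref{thm:density}. Then $V$ carries infinitely many non-isomorphic periodic bundles of rank $r$. They come from non-isomorphic representations of $\pi_1(V)$, so the hypothesis of (1) fails. In (2), all periodic bundles become trivial on $V'$. By Proposition \ref{prop:param} (2), so do all bundles in a dense open subset of $Z$. This subset contains $x_n$ for infinitely many $n$, so $g^*(E_n)$ is trivial by Lemma \ref{lem:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\pi_1(V)$ is trivial, apply Theorem \ref{thm:refined} (1). Conversely, assume as we may that $V$ is reduced, and let $\pi:T\to V$ be a connected finite \'etale cover. The relative Frobenius makes the constant sequence $\pi_*\calO_T$ into an $F$-divided bundle. A map to it from the trivial object of rank $1$ is a compatible system of $p$-power roots in the complete noetherian local ring $H^0(T,\calO_T)$. Such systems come from $k$, so they form a space of dimension $1$. If $\pi_*\calO_T$ is trivial as an $F$-divided bundle, then $\pi$ has degree $1$.
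\end{proof}

\subsection{Examples}\label{ss:ex}

We first check that $A$ must be complete.

\begin{example}\label{ex:hens}
Let $k=\overline{\F}_p$, and let $A$ be the henselisation of $k[x,y]$ at the origin. Its punctured spectrum is simply connected by purity of the branch locus. For $\alpha=\sum a_np^n\in\Z_p$, take $E_n=\calO_V$, with transition maps given by multiplication by $(1+x)^{a_n}$. A trivialisation is a sequence of units $u_n\in A$ with $u_n=(1+x)^{a_n}u_{n+1}^p$. This forces $u_0$ to be a scalar multiple of $(1+x)^\alpha\in k[[x,y]]$. As $A$ is countable, the $F$-divided bundle is non-trivial for all but countably many $\alpha$.
\end{example}

In general, $F$-divided bundles are only approximated by \'etale covers, and are not trivialised by them.

\begin{example}
Let $A$ be the completion of a normal cone over an ordinary elliptic curve $C$, so that $\mathrm{Pic}^0(C)$ injects into $\mathrm{Pic}(V)$. Choose line bundles $L_n$ of exact order $p^n$ with $L_{n+1}^{\otimes p}\simeq L_n$. An $F$-divided line bundle that is trivial on a Galois \'etale cover comes from a character with values in $k^*$, and so has order prime to $p$. Hence no finite \'etale cover of $V$ trivialises $(L_n)$. The periodic points in Theorem \ref{thm:density} are the torsion points of $\mathrm{Pic}^0(C)$ of order prime to $p$.
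\end{example}

Finally, the existence of $F$-divided bundles on $V$ cannot be read off from the exceptional divisor of a resolution.

\begin{example}\label{ex:artin}
In characteristic $5$, consider the rational double points
\[ z^2+x^3+y^5=0\qquad\text{and}\qquad z^2+x^3+y^5+xy^4=0. \]
For both, the reduced exceptional divisor of the minimal resolution is the $E_8$ tree of projective lines, which is simply connected. By \cite{Art}, the local fundamental groups are trivial and $\Z/5$ respectively. So, by Theorem \ref{thm:main}, the second singularity has non-trivial stratified bundles on its punctured spectrum, while the first has none.
\end{example}

\end{document}
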